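\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{define}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathcal M}
\newcommand{\cL}{\mathcal L}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}

\title[Brakke flows near triple junctions]{Brakke flows near triple junctions:\\ unconditional regularity in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that a $k$-dimensional Brakke flow in $\R^n$, possibly with a forcing term, which is weakly close to a static multiplicity 1 triple junction consists of three $C^{1,\zeta}$ sheets meeting at 120 degree angles along a common boundary. The estimate is linear in the $L^2$ distance and holds up to the final time. This extends a theorem of Tonegawa and Wickramasekera on planar networks to every dimension and codimension, and it removes the structural hypothesis on one-dimensional slices from the recent theorem of Stuvard and Tonegawa. The main step is a compactly supported version of Huisken's monotonicity inequality whose error is quadratic in the distance to the junction. We deduce a partial regularity theorem, and we show that in the absence of forcing the sheets are smooth up to their common boundary.
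\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The aim of this paper is to determine the structure of a $k$-dimensional Brakke flow in $\R^n$, for arbitrary $1\le k<n$, in a region where it is weakly close to a static multiplicity 1 triple junction $J$. Here $J$ consists of three half-planes meeting at 120 degree angles along a $(k-1)$-dimensional subspace, its \emph{spine}.

Brakke \cite{Bra} formulated mean curvature flow for varifolds so as to allow singular surfaces, such as the grain boundaries of a metal. Near a multiplicity 1 plane his flows are regular \cite{Bra,KT,Ton,ST24}. The triple junction is the simplest static singular model. In the time-independent case it is well understood through the work of Taylor \cite{Tay} on soap films and of Simon \cite{Sim} on stationary varifolds. Higher regularity in that case is due to Kinderlehrer--Nirenberg--Spruck \cite{KNS} and Krummel \cite{Kru}.

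For flows there are three earlier results. Tonegawa and Wickramasekera \cite{TW} developed a parabolic form of Simon's blow-up method and proved regularity near $J$ when $k=1$ and $n=2$. They used the fact that an $L^2$ curvature bound determines the topology of a nearly straight network. Schulze and White \cite{SW} treated, in all dimensions, flows that are already smooth with triple edges, and a related class of Brakke flows. Stuvard and Tonegawa \cite{ST25} proved $C^{1,\zeta}$ regularity in all dimensions under an additional hypothesis, called (A6) there. It bounds from below the length and the second moment of the slices of the flow orthogonal to the spine. They verified (A6) for multi-phase flows and for flows of currents mod 3, and they left open whether an unconditional theorem should be expected.

We show that no additional hypothesis is needed. The precise statement is Theorem \ref{main}.

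\medskip\noindent
{\bf Theorem 1.} \emph{A $k$-dimensional Brakke flow in $\R^n$ which is weakly close to $J$ consists, in a smaller space-time region, of three $C^{1,\zeta}$ sheets meeting at 120 degree angles along a common $C^{1,\zeta}$ boundary. Its $C^{1,\zeta}$ distance to $J$ is bounded by a constant times its $L^2$ distance to $J$.}
\medskip

As in \cite{TW,ST25}, the velocity may contain a forcing term in a subcritical Lebesgue class, whose norm then enters the estimate. White's stratification theorem gives the following consequence (Theorem \ref{partial}). It was known for planar networks \cite{TW} and for the two classes of flows treated in \cite{ST25}.

\medskip\noindent
{\bf Theorem 2.} \emph{In the region where the Gaussian density is less than 2, a $k$-dimensional Brakke flow is locally a regular surface or a regular triple junction, away from a closed set of parabolic Hausdorff dimension at most $k$.}
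\medskip

Krummel \cite{Kru} proved that a moving junction of parabolic class $C^{2,\alpha}$ is smooth. For $k\ge2$ this leaves a gap between $C^{1,\zeta}$ and $C^{2,\alpha}$, which we close in Theorem \ref{smooth}.

\medskip\noindent
{\bf Theorem 3.} \emph{If there is no forcing term, the sheets in Theorem 1 and their common boundary are of class $C^\infty$.}
\medskip

\noindent
{\bf An outline of the proof of Theorem 1:} Let $e$ be the $L^2$ distance of the flow to $J$ plus the norm of the forcing term. The blow-up method needs the bound
\begin{equation}\label{intro}
\iint \Big|h+\frac{X^\perp}{2|t|}\Big|^2\rho\,d\|V_t\|dt\le Ce^2
\end{equation}
near a point $(0,0)$ of Gaussian density at least $3/2$. Here $h$ is the mean curvature and $\rho$ is the backwards heat kernel. Localizing Huisken's formula produces weighted area integrals over regions that meet the spine. These must be compared with the same integrals over $J$, with an error $O(e^2)$. In \cite{TW} the comparison uses one-dimensionality, and in \cite{ST25} it uses (A6).

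Our argument needs only \emph{upper} bounds for area. We add to Brakke's inequality the first variation along a vector field parallel to the spine, chosen so that area appears with a non-negative weight. We then remove this area term by the first variation along a field that points away from the spine, as Simon does in the stationary case. Because the weight is non-negative, the second step produces the tilt of the flow along the spine with a favorable sign, and this term absorbs the errors made in the first step. The remaining area integral is supported where the flow is a graph. The result is Proposition \ref{key}, which contains \eqref{intro} and also bounds $h$ and the tilt in $L^2$.

From there we follow the scheme of \cite{Sim,TW,ST25}. In particular, the existence of junction points in every slice, the weighted decay estimate, the estimate for the position of the junction points and the reflection of the blow-up are adapted from those papers. We include the proofs, so that nothing depends on statements proved under (A6). Simon's radial field has also been used with a Gaussian weight by Fang and Han \cite{FH}, for globally defined smooth flows near cylinders over smooth minimal cones.

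\medskip\noindent
{\bf Organization of the paper:} Sec.\,2 contains the notation, the results that we quote and the main theorems. Sec.\,3 describes the flow away from the spine and finds junction points. Sec.\,4 contains the localized monotonicity inequality. Sec.\,5 and Sec.\,6 show that the $L^2$ distance does not concentrate near the spine. The blow-up is analyzed in Sec.\,7. The three theorems are proved in Sec.\,8, Sec.\,9 and Sec.\,10.

\section{Notation, background and the main theorems}

\subsection{Basic notation}
Write $X=(x,y)\in\R^{n-k+1}\times\R^{k-1}=\R^n$, and identify $x$ with $(x,0)$ and $y$ with $(0,y)$. When $k=1$ the variable $y$ is absent. Let $\Pi=\{x=0\}$. Fix unit vectors $w_1,w_2,w_3\in\R^{n-k+1}$ with sum zero, and set
\[
H_j=\{sw_j+y: s\ge0,\ y\in\Pi\},\qquad J=H_1\cup H_2\cup H_3,\qquad d_J=\dist(\cdot,J).
\]
A \emph{triple junction} is an image of $J$ under a rigid motion. We identify a subspace with the orthogonal projection onto it. Let $T_j$ be the $k$-plane containing $H_j$, with coordinates $(s,y)$, and let $N_j=T_j^\perp$.

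For a $k$-plane $S$ we write $v^\perp=S^\perp v$, and we define the tilt along the spine by $\omega^2=S^\perp\cdot\Pi$. Thus $S\cdot\Pi=k-1-\omega^2$, and $|v^\perp|\le\omega|v|$ for $v\in\Pi$.

For $z=(Z,t_0)$ let $P_R(z)=B_R(Z)\times(t_0-R^2,t_0]$, and let $P_R=P_R(0,0)$. We write $\|f\|_{C^{1,\zeta}}=\sup|f|+\sup|\nabla f|+[f]_{1+\zeta}$. Here $[f]_{1+\zeta}$ is the sum of the $\zeta$-H\"older seminorm of $\nabla f$ in the parabolic metric and the $\frac{1+\zeta}2$-H\"older seminorm of $f$ in time. We often use that $|\nabla g|^2\le Cg$ whenever $g\ge0$ has Lipschitz gradient on $\R^n$.

\subsection{Brakke flows with forcing}
Fix $p\in[2,\infty)$ and $q\in(2,\infty)$ with
\[
\zeta=1-\frac kp-\frac2q>0 .
\]
A \emph{flow} in $U\times I$ is a family of $k$-varifolds $V_t$ in $U$ and vector fields $u(\cdot,t)$, $t\in I$, with the following properties. We abbreviate $\int\!\int F(X,S,t)\,dV_t(X,S)\,dt$ to $\iint F$.
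\begin{itemize}
\item[(A1)] For a.e.\ $t$, $V_t$ is integral and has generalized mean curvature $h$. Moreover $\iint|h|^2$ is finite on compact subsets of $U\times I$.
\item[(A2)] $\|V_t\|(B_r(X))\le E_1r^k$ whenever $B_r(X)\subset U$ and $t\in I$.
\item[(A3)] $\|u\|_{p,q}=\big(\int_I(\int_U|u|^p\,d\|V_t\|)^{q/p}dt\big)^{1/q}<\infty$.
\item[(A4)] For $t_1<t_2$ in $I$ and every $C^1$ function $\phi\ge0$ with compact support in space,
\[
\|V_t\|(\phi(\cdot,t))\Big|_{t_1}^{t_2}\le\int_{t_1}^{t_2}\!\!\int(\nabla\phi-\phi h)\cdot(h+u^\perp)+\partial_t\phi\ d\|V_t\|dt .
\]
\end{itemize}
A Brakke flow is the case $u=0$. Let $\M$ be the support of $d\|V_t\|dt$ in $U\times I$, and let $M_t$ be its slice at time $t$. For a triple junction $J'$ we define the scale invariant quantities
\begin{gather*}
\mu(J',P_R(z))=\Big(R^{-k-4}\iint_{P_R(z)}d_{J'}^2\Big)^{1/2},\qquad
\|u\|(P_R(z))=R^\zeta\|u\|_{p,q;P_R(z)},\\
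e(J',P_R(z))=\mu(J',P_R(z))+\|u\|(P_R(z)).
\end{gather*}

\subsection{Background}
For a.e.\ $t$ the vector $h$ is normal to $S$ \cite[Ch.\,5]{Bra}, and
\begin{equation}\label{fv}
\int\cL(Y)\,dV_t=0\quad\text{for all }Y\in C^1_c,\qquad\text{where }\cL(Y)=S\cdot\nabla Y+Y\cdot h .
\end{equation}
By (A4) and Young's inequality, every $0\le\phi\in C^2_c(U)$ satisfies
\begin{equation}\label{mass}
\|V_t\|(\phi)\Big|_{t_1}^{t_2}+\frac12\iint\phi|h|^2\le C(\phi,E_1)\Big(t_2-t_1+\iint|u|^2\Big).
\end{equation}
For $z=(Z,t_0)$ and $\tau=t_0-t>0$ put
\[
\rho=\rho_z=(4\pi\tau)^{-k/2}\exp\Big(-\frac{|X-Z|^2}{4\tau}\Big),\qquad
\Phi=h-\frac{(\nabla\rho)^\perp}{\rho}=h+\frac{(X-Z)^\perp}{2\tau}.
\]
Then
\begin{equation}\label{Lrho}
\cL(\rho Y)=\rho\,S\cdot\nabla Y+\nabla\rho\cdot Y+\rho\,Y\cdot\Phi .
\end{equation}
Take $\phi=\rho\psi$ in (A4) and add $\cL(\psi\nabla\rho)$ to the integrand. The identity $\partial_t\rho+S\cdot\nabla^2\rho+|(\nabla\rho)^\perp|^2/\rho=0$ then gives Huisken's inequality \cite{Hui}: for $t_1<t_2<t_0$,
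\begin{equation}\label{huisken}
\begin{split}
\|V_t\|(\rho\psi)\Big|_{t_1}^{t_2}\le\iint&-\rho\psi|\Phi|^2+\rho\nabla\psi\cdot\Phi+\nabla\rho\cdot\nabla\psi+\rho\,\partial_t\psi\\
&+\rho(\nabla\psi-\psi\Phi)\cdot u^\perp .
\end{split}
\end{equation}
H\"older's inequality and (A2) give, on compact subsets of $U$ and uniformly in $z$,
\begin{equation}\label{force}
\int_{t_1}^{t_2}\!\!\int\rho|u|^2\,d\|V_t\|dt\le C(t_2-t_1)^\zeta\|u\|_{p,q}^2 .
\end{equation}
Take $\psi=\vartheta(X)\in C^2_c(U)$ in \eqref{huisken} and subtract $\cL(\rho\nabla\vartheta)$. On bounded time intervals we obtain
\begin{equation}\label{mono}
\|V_t\|(\rho\vartheta)\Big|_{t_1}^{t_2}\le C(\vartheta,E_1)\big(t_2-t_1+(t_2-t_1)^\zeta\|u\|_{p,q}^2\big).
\end{equation}

We quote the following results.

\smallskip\noindent
{\bf (F1)} (See \cite[Sec.\,6]{KT}.) If $\vartheta=1$ near $Z$, the Gaussian density $\Theta(z)=\lim_{t\uparrow t_0}\|V_t\|(\rho_z\vartheta)$ exists. It is upper semicontinuous, it is at least 1 on $\M$, and it vanishes off $\M$. After the initial time, $\spt\|V_t\|\subset M_t$. We call $z$ a \emph{junction point} if $\Theta(z)\ge3/2$.

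\smallskip\noindent
{\bf (F2)} (See \cite{Ilm}, and \cite[Sec.\,9]{TW} for the forcing term.) A sequence of flows with a common $E_1$ and with $\|u\|_{p,q}\to0$ has a subsequence converging to a Brakke flow, and $\Theta$ is upper semicontinuous under this convergence. In particular, tangent flows exist.

\smallskip\noindent
{\bf (F3)} (\cite[Theorems 2.2 and 2.3]{ST24}, extending \cite{KT,Ton}.) Let $T$ be a $k$-plane, let $\mathcal Z_r=\{|TX|<r\}$, and let $\phi_T$ be the fixed cut-off function of $|TX|$ used in \cite{ST24}. Consider a flow in $\mathcal Z_2\times[-1,0]$ which has multiplicity 1 for a.e.\ $t$. Suppose that $\|V_{-4/5}\|(\phi_T^2)\le\frac32\int_T\phi_T^2$, that $M_0\cap\mathcal Z_{1/2}\ne\emptyset$, and that $e_T=(\iint|T^\perp X|^2)^{1/2}+\|u\|_{p,q}$ is small. Then for $-1/4\le t<0$ the set $\spt\|V_t\|\cap\mathcal Z_{1/2}$ is the graph over $T$ of a function $f(\cdot,t)$, and $\|f\|_{C^{1,\zeta}}\le Ce_T$. If $u=0$, the graph is a smooth mean curvature flow and each derivative of $f$ is bounded by a constant times $e_T$.

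\smallskip\noindent
{\bf (F4)} (White's stratification theorem \cite[Theorem 8.2]{Whi}, applied to flows with forcing as in \cite[Sec.\,9]{TW} and \cite{ST25}.) Let $I$ be open. Outside a set of parabolic Hausdorff dimension at most $k$, every point $z\in\M$ has a static tangent flow which is a stationary sum of $2\Theta(z)$ half-planes, counted with multiplicity, with a common boundary.

\subsection{The main theorems}

\begin{thm}\label{main}
Fix $E_1$, $\nu\in(0,1)$ and a function $0\le\phi_0\in C^2_c(B_5)$ with $\int_J\phi_0>0$. There are $\varepsilon>0$, depending on these data and on $n,k,p,q$, and $C=C(n,k,p,q)$ with the following property. Suppose that a flow in $B_5\times[-25,0]$ satisfies
\begin{equation}\label{hyp}
e=e(J,P_5)<\varepsilon,\qquad \|V_{-25}\|(\phi_0)\le(2-\nu)\int_J\phi_0\,d\mathcal H^k,
\end{equation}
and one of the following conditions:
\begin{itemize}
\item[(a)] $M_0$ meets each of the three balls $B_{1/2}(2w_j)$;
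\item[(b)] $\Theta(0,0)\ge3/2$.
\end{itemize}
Let $Q=\{|y|<1\}\times(-1,0]$ and $\Omega=\{|x|<1,\,|y|<1\}$. Then there are functions $a:Q\to\R^{n-k+1}$ and
\[
f_j:D_j=\{(s,y,t):(y,t)\in Q,\ a(y,t)\cdot w_j\le s\le1\}\to T_j^\perp,\qquad j=1,2,3,
\]
such that for $-1<t\le0$
\[
M_t\cap\Omega=\Omega\cap\bigcup_{j=1}^3\{sw_j+y+f_j(s,y,t):(s,y,t)\in D_j\}.
\]
The three graphs intersect exactly in their common boundary $\{(a(y,t),y)\}$, where they meet at 120 degree angles, and
\begin{equation}\label{est}
\|a\|_{C^{1,\zeta}(Q)}+\sum_{j=1}^3\|f_j\|_{C^{1,\zeta}(D_j)}\le Ce .
\end{equation}
In $\Omega$ we have $\spt\|V_t\|=M_t$ for every $t\in(-1,0)$, and $V_t=|M_t|$ for a.e.\ such $t$.
\end{thm}

\noindent
{\bf Remarks:} {\bf (1)} The mass bound in \eqref{hyp} excludes higher multiplicity. Conditions (a) and (b) exclude the sudden loss of a sheet, which Brakke's inequality permits. Suppose that, as in \cite{TW}, one knows only that some mass survives until $t=0$. Then by Lemma \ref{limit} the analogue of (a) holds at time $-\delta$ once $\varepsilon$ is small in terms of $\delta$, and the proof gives the conclusion up to time $-\delta$.

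\noindent
{\bf (2)} If one tangent flow at a point agrees with a multiplicity 1 triple junction for $t<0$, then case (b) applies to suitable rescalings. Hence all tangent flows at that point agree with it for $t<0$.

\begin{thm}\label{partial}
Consider a flow in $U\times I$ with $I$ open. Assume that every static tangent flow which is invariant under translation along a $(k-1)$-plane has density less than 2. Then there is a closed set $\Sigma\subset U\times I$ of parabolic Hausdorff dimension at most $k$ with the following property. Near each point outside $\Sigma$, the set $\M$ is empty, or is a $C^{1,\zeta}$ graph, or is a $C^{1,\zeta}$ triple junction as in Theorem \ref{main}.
\end{thm}

The assumption is automatically satisfied in the open set $\{\Theta<2\}$.

\begin{thm}\label{smooth}
If $u=0$ in Theorem \ref{main}, then $a$ is of class $C^\infty$, and each $f_j$ is of class $C^\infty$ up to the boundary $\{s=a\cdot w_j\}$.
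\end{thm}

\section{A graph representation away from the spine of $J$}

\begin{lemma}\label{limit}
Let $\{V^m_t\}$ be flows in $P_R$ with a common $E_1$ and with $e(J,P_R)\to0$. Along a subsequence, $\|V^m_t\|\to\theta(t)\,\mathcal H^k\llcorner J$ for a.e.\ $t$, where $\theta$ is non-increasing and integer-valued. If $\theta\equiv1$, the convergence holds for every $t\in(-R^2,0)$. If points of $\M^m$ converge to $(Z,t_0)\in P_R$, then $Z\in J$ and $\theta(t)\ge1$ for $t<t_0$.
\end{lemma}

\begin{proof}
We argue as in \cite[Sec.\,3]{TW}. By \eqref{mass} and Helly's theorem, a subsequence of $\|V_t^m\|$ converges for every $t$ to a measure $\lambda_t$, and $\lambda_t(\phi)-C(\phi)t$ is non-increasing for each $0\le\phi\in C^2_c$. By \eqref{mass}, Fatou's lemma and Allard's compactness theorem \cite{All}, for a.e.\ $t$ the measure $\lambda_t$ is the weight of an integral varifold supported in $J$ with $h\in L^2_{loc}$.

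Since $h$ is normal, the constancy theorem shows that the multiplicity is a constant $\theta_j$ on each $H_j$. The first variation has no singular part on $\Pi$, so $\sum\theta_jw_j=0$ and the $\theta_j$ have a common value $\theta(t)$. The monotonicity of $\lambda_t(\phi)-C(\phi)t$ prevents $\theta$ from increasing, and it identifies $\lambda_t$ at every interior time if $\theta\equiv1$.

For the last claim, let $\vartheta$ be a cut-off function supported in an arbitrarily small ball about $Z$. By (F1) and \eqref{mono}, $\lambda_t(\vartheta)>0$ for all $t<t_0$ close to $t_0$.
\end{proof}

We now introduce hypotheses that pass easily to smaller scales.

\begin{define}
A flow in $P_R(z)$, $z=(Z,t_0)$, is \emph{admissible} relative to $Z+OJ$, where $O\in SO(n)$, if $M_{t_0}$ meets each of the balls $B_{R/8}(Z+\frac R2Ow_j)$ and
\begin{equation}\label{ent}
\int_{B_R(Z)}\rho_{(Z',t+\tau)}(\cdot,t)\,d\|V_t\|\le\frac74\quad\text{for all }Z'\in\R^n,\ \tau>0,\ t\in(t_0-R^2,t_0].
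\end{equation}
\end{define}

Condition \eqref{ent} implies (A2) with $E_1=E_1(k)$, and it implies that $V_t$ has multiplicity 1 for a.e.\ $t$.

\begin{lemma}\label{entropy}
Under the hypotheses of Theorem \ref{main}, \eqref{ent} holds in $P_{9/2}$ if $\varepsilon$ is small. In particular, in case (a) the flow is admissible in $P_4$ relative to $J$.
\end{lemma}

\begin{proof}
Consider a sequence of such flows with $e\to0$. By \eqref{hyp} and \eqref{mass}, $\theta\le1$ near $t=-25$. Either of (a) and (b) gives $\theta\ge1$. Hence $\theta\equiv1$.

Let $\vartheta\in C^2_c(B_5)$ be a cut-off function equal to 1 on $B_{9/2}$. Given a small $\delta>0$, fix finitely many times such that each $t\in(-81/4,0]$ satisfies $\delta\le t-t'\le2\delta$ for one of them, $t'$. By \eqref{mono}, the integral in \eqref{ent} is at most
\[
\|V^m_{t'}\|\big(\vartheta\rho_{(Z',t+\tau)}(\cdot,t')\big)+C\delta+o(1).
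\]
The test functions here are uniformly bounded and equicontinuous. All Gaussian integrals of $J$ are at most $3/2$, because they increase with the scale and tend to $3/2$. So the last expression is at most $3/2+C\delta+o(1)$, uniformly in $Z'$, $\tau$ and $t$.
\end{proof}

From here to the end of Sec.\,6, the flow is admissible in $P_4$ relative to $J$, and $e=e(J,P_4)$. Constants depend only on $n,k,p,q$ unless indicated otherwise.

\begin{prop}\label{graph}
For each $\sigma\in(0,1/4)$ there are $\varepsilon(\sigma)>0$ and $C(\sigma)$ such that the following hold if $e\le\varepsilon(\sigma)$.
\begin{itemize}
\item[(i)] For $-10<t\le0$, the set $M_t\cap B_3\cap\{|x|\ge\sigma\}$ consists of three graphs, over domains in $H_j$, of functions $f_j(\cdot,t)$ with values in $T_j^\perp$, and $\|f_j\|_{C^{1,\zeta}}\le C(\sigma)e$. In this region $\Theta=1$ on $\M$, $\spt\|V_t\|=M_t$ for $t<0$, and $V_t=|M_t|$ for a.e.\ $t$.
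\item[(ii)] For every $|y|\le2$ and $t\in[-4,0]$ there is a junction point $(\xi,y,t)$ with $|\xi|<\sigma$.
\end{itemize}
\end{prop}

\begin{proof}
(i) Consider any sequence of admissible flows with $e\to0$. In Lemma \ref{limit} we have $\theta\equiv1$, and the sets $M^m_t$ lie in shrinking neighborhoods of $J$, locally uniformly. Cover the relevant part of $H_j\times[-10,0]$ by finitely many small cylinders away from $\Pi$. In each of them, restrict the flow to a neighborhood of $H_j$ and apply (F3).

For large $m$ all the hypotheses of (F3) follow from Lemma \ref{limit}, except non-vanishing in the cylinders with final time $0$. Admissibility provides this in one cylinder near $2w_j$. The conclusion of (F3) in one cylinder provides it in the neighboring ones, and hence in all of them by connectedness.

On the space-time graphs the multiplicity is 0 or 1 almost everywhere. At a parabolic Lebesgue point with value 0 we would have $\Theta=0$, contrary to (F1). So the multiplicity is 1, and $\Theta=1$ on the graphs.

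(ii) Apply (i) with $\sigma/2$ in place of $\sigma$. Suppose that the slice $\{|x|\le\sigma\}$ over some $(y_0,t_0)$ contains no junction point. By upper semicontinuity the same is true over all $(y,t)$ in a non-empty open set $\mathcal O\subset\{t<0\}$.

Let $\mathcal N$ be the set of points of $\M\cap\{|x|\le\sigma\}$ over $\mathcal O$ near which $\M$ is not a $C^{1,\zeta}$ graph. A stationary sum of fewer than three half-planes is a multiplicity 1 plane. So by (F4) and (F3), $\mathcal N$ has parabolic dimension at most $k$. The $(y,t)$-space has parabolic dimension $k+1$, so the projection of $\mathcal N$ is a relatively closed null subset of $\mathcal O$.

Choose a time $t$ and a ball $B\subset\Pi$ such that $B\times\{t\}\subset\mathcal O$ misses this projection. Then $M_t\cap\{|x|\le\sigma,\ y\in B\}$ is a $C^1$ manifold with boundary which projects properly to $B$. The projection of its boundary therefore has degree zero mod 2. But by (i) the boundary has three components, each projecting homeomorphically onto $B$. This is a contradiction.
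\end{proof}

We record a consequence of (i).

\smallskip\noindent
{\bf (R)} Let $\lambda\in(0,1]$, and let $e$ be small in terms of $\lambda$. Suppose that $z=(Z,t_0)\in P_2$, $\dist(Z,\Pi)\le\lambda/100$, $|O-I|\le1/100$ and $\lambda\le R\le1$. Then the flow is admissible in $P_R(z)$ relative to $Z+OJ$.
\smallskip

From now on $e$ is assumed to be smaller than a constant depending on $n,k,p,q$.

\section{A priori estimates I: the localized monotonicity inequality}

The cones $\mathcal C_j=\{x\ne0:\dist(X,H_j)\le|x|/2\}$ are disjoint. Fix a function $D=D(x)$ which is positively homogeneous of degree 2 and smooth for $x\ne0$, which equals $|N_jX|^2$ on $\mathcal C_j$, and which is positive on the rest of $\{x\ne0\}$. Then $\nabla D$ is Lipschitz and $D$ is comparable to $d_J^2$.

Let $\mathfrak q=S\cdot N_j=|SN_j|^2=|S^\perp T_j|^2$ on $\mathcal C_j$, and let $\mathfrak q=0$ elsewhere. For $x\ne0$,
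\begin{equation}\label{Dq}
\begin{gathered}
S\cdot\nabla^2D\ge2\mathfrak q-\frac{CD}{|x|^2},\qquad |S\nabla D|\le2(\mathfrak qD)^{1/2}+\frac{CD}{|x|},\\
|x^\perp|^2\le C(|x|^2\mathfrak q+D).
\end{gathered}
\end{equation}
On $\mathcal C_j$ these follow from $\nabla D=2N_jX$ and $x=(x\cdot w_j)w_j+N_jX$. Elsewhere they follow from $D\ge c|x|^2$.

The first estimate is a variant of the Caccioppoli inequality for the height of a flow above a plane (cf.\ \cite{Bra,KT}).

\begin{lemma}\label{cacc}
Let $\gamma\ge0$ be a Lipschitz function on $B_4\times[t_1,t_2]$ which has compact support in space, vanishes on $\Pi$ and satisfies $\gamma^2\in C^1$. Then
\begin{equation}\label{cac}
\|V_t\|(\gamma^2D)\Big|_{t_1}^{t_2}+\iint\gamma^2\mathfrak q\le\iint D\Big(\partial_t\gamma^2+C_1|\nabla\gamma|^2+C_1\frac{\gamma^2}{|x|^2}\Big)+C\gamma^2|u|^2 .
\end{equation}
In particular,
\begin{equation}\label{xperp}
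\iint_{P_3}|x^\perp|^2\le Ce^2 .
\end{equation}
\end{lemma}

\begin{proof}
Use $\gamma^2D$ in (A4). By \eqref{fv} and \eqref{Dq},
\begin{align*}
\int\gamma^2\nabla D\cdot h\,dV_t&=-\int\gamma^2S\cdot\nabla^2D+2\gamma\nabla\gamma\cdot S\nabla D\,dV_t\\
&\le\int-\gamma^2\mathfrak q+CD\Big(|\nabla\gamma|^2+\frac{\gamma^2}{|x|^2}\Big)dV_t .
\end{align*}
The other terms containing $h$ satisfy
\[
-\gamma^2D|h|^2+2\gamma D\nabla\gamma\cdot h-\gamma^2Dh\cdot u^\perp\le2D|\nabla\gamma|^2+\gamma^2D|u|^2 .
\]
Since $|\nabla D|^2\le CD$ and $D\le C|x|^2$,
\[
|\nabla(\gamma^2D)||u|\le CD\big(|\nabla\gamma|^2+\gamma^2|x|^{-2}\big)+C\gamma^2|x|^2|u|^2 .
\]
This proves \eqref{cac}. For \eqref{xperp}, take $\gamma=|x|\vartheta$, where $\vartheta$ is a cut-off function supported in $P_{7/2}$ and equal to 1 on $P_3$, and use the last inequality in \eqref{Dq}.
\end{proof}

The next proposition is the main estimate of the paper. In it $\rho=\rho_{(0,0)}$ and $\tau=-t$.

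\begin{prop}\label{key}
There is $\tau_0=\tau_0(k)\in(0,1)$ such that, if $\Theta(0,0)\ge3/2$, then
\begin{equation}\label{keyest}
\int_{-\tau_0/2}^0\int_{B_{1/4}}\rho|\Phi|^2\,dV_tdt+\int_{-4\tau_0/5}^{-3\tau_0/5}\int_{B_{1/4}}|h|^2+\omega^2\,dV_tdt\le Ce^2 .
\end{equation}
\end{prop}

\begin{proof}
{\bf Step 1: the cut-off along the spine.} In this proof $r=|y|$ and $\hat y=y/r$. Choose $\eta=\eta(r)$, smooth on $[0,2)$, with
\[
\eta=1\text{ on }[0,1],\qquad\eta'<0\text{ on }(1,2),\qquad\eta=(2-r)_+^{10}\text{ on }[3/2,\infty).
\]
Choose a smooth function $0\le\kappa(r)\le1$ which vanishes on $[0,5/4]$ and equals 1 on $[3/2,\infty)$. Put
\[
b=\kappa\nabla\eta,\qquad\Lambda=(\eta')^2/\eta,
\]
with $\Lambda=0$ for $r\ge2$. On $[3/2,2)$ we have $(\kappa\eta')'=\frac9{10}\Lambda$. On $[0,3/2]$ both $|(\kappa\eta')'|$ and $\Lambda$ are bounded by a multiple of $|\eta'|$. So for some constant $C_0$,
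\begin{equation}\label{C0}
\big|(\kappa\eta')'-\tfrac9{10}\Lambda\big|\le C_0|\eta'|\quad\text{for all }r .
\end{equation}
Let $\tau_0=(6C_0+2k+4)^{-1}$ and
\[
W_0=\dv b+\frac{\nabla\rho}{\rho}\cdot(\nabla\eta+b)=(\kappa\eta')'+(k-2)\frac{\kappa\eta'}{r}+\frac{r(1+\kappa)|\eta'|}{2\tau}.
\]
Since $r\ge1$ wherever $\eta'\ne0$, \eqref{C0} gives
\begin{equation}\label{W0}
W_0\ge\tfrac9{10}\Lambda+2(C_0+1)|\eta'|\ge0\qquad\text{for }0<\tau\le\tau_0 .
\end{equation}
Next, $S^\perp\cdot\nabla b=(\kappa\eta')'|\hat y^\perp|^2+r^{-1}\kappa\eta'(\omega^2-|\hat y^\perp|^2)$, and $|\hat y^\perp|\le\omega$. Hence
\[
-S^\perp\cdot\nabla b\le-\tfrac9{10}\Lambda|\hat y^\perp|^2+(C_0+1)|\eta'|\omega^2 .
\]
Since $\Phi$ is normal,
\[
(\nabla\eta+b)\cdot\Phi\le2|\eta'||\hat y^\perp||\Phi|\le\tfrac34\eta|\Phi|^2+\tfrac43\Lambda|\hat y^\perp|^2 .
\]
We add these two inequalities. As $0<\frac43-\frac9{10}<\frac9{20}$, \eqref{W0} yields
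\begin{equation}\label{sign}
(\nabla\eta+b)\cdot\Phi-S^\perp\cdot\nabla b\le\tfrac34\eta|\Phi|^2+\tfrac12W_0\,\omega^2\qquad\text{for }0<\tau\le\tau_0.
\end{equation}
When $k=1$ we simply take $\eta=1$, $b=0$, $W_0=0$ and $\tau_0=1/2$.

\smallskip
{\bf Step 2: the weights.} Let $\chi(t)$ be smooth, with $\chi=0$ for $t\le-\tau_0$, $\chi=1$ for $t\ge-\tau_0/2$, and $\chi'>0$ in between. Let $0\le\beta\le1$ be a smooth function of $|x|$, equal to 1 for $|x|\le1/4$ and to 0 for $|x|\ge1/2$. Define
\begin{gather*}
\psi=\chi\eta\beta,\qquad W=\chi'\eta+\chi W_0,\\
\bar\rho(x,y,t)=\int_0^1\rho(\lambda x,y,t)\,d\lambda,\qquad\varphi=\beta W\bar\rho .
\end{gather*}
Then $W\ge0$, $\bar\rho\ge\rho$ and $\bar\rho+x\cdot\nabla\bar\rho=\rho$. We claim that
\begin{equation}\label{phi}
\varphi\ge\beta\rho W,\qquad \tau^{-2}\varphi+|\nabla^2\varphi|\le C,\qquad|\nabla\varphi|^2\le C\varphi,\qquad\varphi^2\le C\rho\psi .
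\end{equation}
The first inequality is clear. On the support of $W$ either $\tau\ge\tau_0/2$ or $|y|\ge1$. There $\bar\rho$ and its derivatives remain bounded after multiplication by any power of $\tau^{-1}$. This gives the second inequality, and the third follows from it. For the fourth, note that $W^2\le C\tau^{-2}\chi\eta$ and
\[
\frac{\bar\rho^2}{\rho}\le(4\pi\tau)^{-k/2}\exp\Big(\frac{|x|^2-|y|^2}{4\tau}\Big).
\]
On the support of $\varphi$ we have $|x|\le1/2$, so $\tau^{-2}\bar\rho^2/\rho$ is bounded there.

\smallskip
{\bf Step 3: an identity.} By \eqref{Lrho} and $\nabla\beta\cdot b=0$,
\[
\cL(\rho\chi\beta b)=\rho\chi\beta\big(\dv b-S^\perp\cdot\nabla b+b\cdot\Phi\big)+\chi\beta\nabla\rho\cdot b-\rho\chi(\nabla\beta)^\perp\cdot b .
\]
Since $S\cdot\nabla x=k-S\cdot\Pi=1+\omega^2$, and $W$ does not depend on $x$,
\[
\cL(\varphi x)=\beta\rho W+W\bar\rho\,x\cdot\nabla\beta+\varphi\omega^2-(\nabla\varphi-\varphi h)\cdot x^\perp .
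\]
We use $\psi$ in \eqref{huisken} with $t_1=-\tau_0$. By \eqref{fv} we may add $\cL(\rho\chi\beta b)-\cL(\varphi x)$ to the integrand. The term $\beta\rho W$ cancels, and we obtain
\begin{equation}\label{identity}
\|V_{t_2}\|(\rho\psi)\le\int_{-\tau_0}^{t_2}\!\!\int G+I_1+I_2+I_3+I_4\ dV_tdt,
\end{equation}
where
\begin{align*}
G&=\chi\eta\,\nabla\rho\cdot\nabla\beta-W\bar\rho\,x\cdot\nabla\beta,\\
I_1&=-\rho\psi|\Phi|^2-\varphi\omega^2+\rho\chi\beta\big((\nabla\eta+b)\cdot\Phi-S^\perp\cdot\nabla b\big),\\
I_2&=\rho\chi\,(\nabla\beta)^\perp\cdot(\eta\Phi-b),\\
I_3&=(\nabla\varphi-\varphi h)\cdot x^\perp,\\
I_4&=\rho(\nabla\psi-\psi\Phi)\cdot u^\perp .
\end{align*}
For the static flow $|J|$, \eqref{identity} is an equality and $I_1,\dots,I_4$ vanish. Letting $t_2\to0$ in this case gives
\begin{equation}\label{cone}
\int_{-\tau_0}^0\int_JG\,d\mathcal H^kdt=\frac32 .
\end{equation}

\smallskip
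{\bf Step 4: estimation of the terms.} By \eqref{sign} and \eqref{phi},
\[
I_1\le-\tfrac14\rho\psi|\Phi|^2-\tfrac12\varphi\omega^2 .
\]

On the support of $\nabla\beta$, the function $\rho$ is bounded and the flow is a graph, by Proposition \ref{graph} with $\sigma=1/5$. There $\omega\le Ce$ and $|(\nabla\beta)^\perp|\le Ce|\nabla\beta|\le Ce\beta^{1/2}$. Hence
\[
I_2\le\tfrac1{16}\rho\psi|\Phi|^2+Ce^2 .
\]

The $x$-gradient of $\varphi$ is a bounded multiple of $x$, so $|\nabla\varphi\cdot x^\perp|\le C|x^\perp|^2+|\nabla\varphi|\,\omega|x^\perp|$. On the support of $\varphi$ we also have $|h|\le|\Phi|+(|x^\perp|+2\omega)/(2\tau)$. Young's inequality and \eqref{phi} give
\[
I_3\le\tfrac1{16}\rho\psi|\Phi|^2+\tfrac18\varphi\omega^2+C|x^\perp|^2 .
\]

By \eqref{W0} we have $\chi|\eta'|\le W$ and $\rho\chi\beta|\eta'|\le\varphi$. Also $|(\nabla\psi)^\perp|\le\chi\beta|\eta'|\omega+|(\nabla\beta)^\perp|$. Hence
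\[
I_4\le\tfrac1{16}\rho\psi|\Phi|^2+\tfrac18\varphi\omega^2+C\rho|u|^2+Ce^2 .
\]

Finally, $G$ is a function of $(|x|,y,t)$. It is supported in $\{1/4\le|x|\le1/2,\ |y|\le2\}$, and $G$ and $\nabla G$ are bounded uniformly in $t$. On the graph of $f_j$ we have $|x|=s+O(e^2)$, and the area element is $1+O(e^2)$. So $\int G\,d\|V_t\|=\int_JG\,d\mathcal H^k+O(e^2)$ for a.e.\ $t$.

\smallskip
{\bf Conclusion.} We insert these estimates in \eqref{identity}, use \eqref{cone}, \eqref{xperp} and \eqref{force}, and let $t_2\to0$. This gives
\begin{equation}\label{final}
\Theta(0,0)+\iint\tfrac1{16}\rho\psi|\Phi|^2+\tfrac14\varphi\omega^2\le\frac32+Ce^2 .
\end{equation}
Since $\Theta(0,0)\ge3/2$, the integral is at most $Ce^2$. As $\psi=1$ on $B_{1/4}\times[-\tau_0/2,0)$, this bounds the first term in \eqref{keyest}. On $B_{1/4}\times[-4\tau_0/5,-3\tau_0/5]$ both $\rho\psi$ and $\varphi$ are bounded below by a positive constant, and $|h|\le|\Phi|+C(|x^\perp|+\omega)$. Together with \eqref{xperp}, this bounds the second term.
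\end{proof}

\section{A priori estimates II: decay of the $L^2$-distance at a junction point}

With \eqref{keyest} in hand, the argument of \cite[Sec.\,5]{TW} applies in every dimension.

\begin{prop}\label{pole}
If $\Theta(0,0)\ge3/2$, then for $-\tau_0/4\le t<0$,
\[
\int_{B_{1/8}}\rho\,d_J^2\,d\|V_t\|\le C|t|^{1/2}e^2 .
\]
\end{prop}

\begin{proof}
Let $\vartheta$ be a cut-off function supported in $B_{1/4}\times(-\tau_0/2,0]$ and equal to 1 on $B_{1/8}\times[-\tau_0/4,0]$. We use $\psi=\tau^{-1/2}\vartheta D$ in \eqref{huisken}. Since $X\cdot\nabla D=2D$, and the derivatives of $\vartheta$ vanish near the pole,
\[
\nabla\rho\cdot\nabla\psi+\rho\,\partial_t\psi=-\frac{\rho\psi}{2\tau}+\tau^{-1/2}D(\nabla\rho\cdot\nabla\vartheta+\rho\,\partial_t\vartheta)\le-\frac{\rho\psi}{2\tau}+CD .
\]
Since $|\nabla\psi|^2\le C\tau^{-1/2}\psi$,
\[
\rho|\nabla\psi|(|\Phi|+|u|)\le\frac{\rho\psi}{2\tau}+C\rho(|\Phi|^2+|u|^2).
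\]
Considering the cases $|X|^2\le\tau^{1/2}$ and $|X|^2>\tau^{1/2}$ separately, we see that $\rho\psi\le C(1+\rho)$. Hence
\[
-\rho\psi|\Phi|^2+\rho\psi|\Phi||u|\le C(1+\rho)|u|^2 .
\]
So the integrand in \eqref{huisken} is at most $C\big(D+\rho|\Phi|^2+(1+\rho)|u|^2\big)$ on the support of $\vartheta$, and it vanishes elsewhere. The claim follows from \eqref{keyest} and \eqref{force}.
\end{proof}

\section{A priori estimates III: the junction points and non-concentration along the spine}

\begin{prop}\label{locate}
Let $z=(\Xi,t_0)\in P_2$ be a junction point, with $\Xi=(\xi,y_0)$. Then $|\xi|\le Ce$, and for $0<t_0-t\le\tau_0/64$,
\begin{equation}\label{polez}
\int_{B_{1/32}(\Xi)}\rho_z\,d_{\xi+J}^2\,d\|V_t\|\le C(t_0-t)^{1/2}e^2 .
\end{equation}
\end{prop}

\begin{proof}
By Proposition \ref{graph}(i), $|\xi|$ is as small as we wish when $e$ is small. By (R), the flow is admissible in $P_1(z)$ relative to $\xi+J$, and $e(\xi+J,P_1(z))\le C(e+|\xi|)$. So Proposition \ref{pole} gives \eqref{polez} with $e+|\xi|$ in place of $e$.

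Fix a small $r>0$, and choose $t$ with $r^2\le t_0-t\le2r^2$ at which the graphs have multiplicity 1. If $e$ is small in terms of $r$, then $B_r(\Xi)\cap\{|x|\ge r/4\}$ contains a piece of area at least $cr^k$ of each graph. On the $j$-th piece we have $\rho_z\ge cr^{-k}$ and $d_{\xi+J}=|f_j-N_j\xi|\ge|N_j\xi|-C(r)e$. Therefore
\[
|\xi|^2\le\sum_{j=1}^3|N_j\xi|^2\le Cr(e+|\xi|)^2+C(r)e^2 ,
\]
with $C$ independent of $r$. Choosing $r$ small gives $|\xi|\le Ce$, and \eqref{polez} follows.
\end{proof}

\begin{prop}\label{tube}
\begin{itemize}
\item[(i)] For every $\sigma\in(0,1)$,
\[
\iint_{P_1\cap\{|x|<\sigma\}}d_J^2\le C\sigma e^2 .
\]
\item[(ii)] If $\delta\in(0,1/16)$ and $e$ is small in terms of $\delta$, then
\[
\int_{-1}^{-\delta}\int_{\{|x|<\sqrt\delta/8,\ |y|<1\}}|h|^2+\omega^2\,dV_tdt\le C(\delta)e^2 .
\]
\end{itemize}
\end{prop}

\begin{proof}
(i) We first show that for $A\ge1$, $0<r\le r(A)$ and $-2\le t\le-r^2$,
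\begin{equation}\label{tubeA}
\int_{\{|x|\le Ar,\ |y|<3/2\}}d_J^2\,d\|V_t\|\le C(A)\,r\,e^2 .
\end{equation}
The tube has mass at most $C(A)r$, and $d_J\le Ar$ in it. This settles the case $r\le e$. If $r>e$, then by Propositions \ref{graph}(ii) and \ref{locate} the tube is covered by $Cr^{1-k}$ balls of radius $C(A)r$ centered at junction points of time $t+r^2$. We have $d_J\le d_{\xi+J}+Ce$, so by \eqref{polez} each ball contributes at most $C(A)r^ke^2$. This proves \eqref{tubeA}.

To treat times close to $0$, we show that for some $\tau_1>0$
\begin{equation}\label{supt}
\int_{B_1}d_J^2\,d\|V_t\|\le Ce^2\qquad\text{for }-\tau_1\le t<0 .
\end{equation}
Let $K=6C_1$, with $C_1\ge1$ as in \eqref{cac}. Let $g\ge0$ be smooth on $[0,\infty)$, with $g(\lambda)=1+K\lambda$ on $[0,1/K]$ and $g=0$ on $[2/K,\infty)$. Put $\Gamma=g(\tau/|x|^2)$, where $\tau=-t$. Where $|x|^2\ge K\tau$ we have $1\le\Gamma\le2$, $|\nabla\Gamma|\le2/|x|$ and $\partial_t\Gamma^2\le-2K/|x|^2$. Hence in that region
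\[
\partial_t\Gamma^2+2C_1|\nabla\Gamma|^2+C_1\Gamma^2|x|^{-2}\le0 .
\]
On the rest of the support of $\Gamma$ we have $K\tau/2\le|x|^2\le K\tau$, and the same expression is at most $C/\tau$.

Choose $\tau_1<1/2$ with $2\tau_1\le r(\sqrt K)^2$. Let $\vartheta$ be a cut-off function supported in $B_{3/2}\times(-2\tau_1,0]$ and equal to 1 on $B_1\times[-\tau_1,0]$. We apply \eqref{cac} with $\gamma=\vartheta\Gamma$, and \eqref{tubeA} with $r=\sqrt\tau$ and $A=\sqrt K$. This gives
\[
\|V_t\|(\gamma^2D)\le Ce^2+C\int_0^{2\tau_1}\tau^{-1}\tau^{1/2}e^2\,d\tau\le Ce^2 .
\]
This bounds the part of the integral in \eqref{supt} where $|x|^2\ge K\tau$, and \eqref{tubeA} bounds the remaining part.

For small $\sigma$, (i) now follows from \eqref{tubeA} when $t\le-\sigma^2$ and from \eqref{supt} when $t>-\sigma^2$. For $\sigma$ bounded below it is trivial.

(ii) Given $|y_0|\le1$ and $t_0\in[-1,-\delta]$, take a junction point $z=(\Xi,t_0+\frac7{10}\tau_0\delta)$ over $y_0$. By (R) and Proposition \ref{locate}, we may apply Proposition \ref{key} in $P_{4\sqrt\delta}(z)$, where the excess relative to $\Xi+J$ is at most $C(\delta)e$. This gives the desired bound on $B_{\sqrt\delta/4}(\Xi)\times\{|t-t_0|\le\tau_0\delta/10\}$. A number of such sets depending only on $\delta$ and $k$ covers the region in (ii).
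\end{proof}

\section{Blow-up analysis and improvement of the space-time $L^2$-distance}

In this section $\{V^m_t\}$ are admissible flows in $P_4$ relative to $J$, with
\[
\Theta^m(0,0)\ge3/2,\qquad 0<e_m\to0,\qquad\|u^m\|(P_4)/e_m\to0 .
\]
By Proposition \ref{graph}, along a subsequence the functions $f^m_j/e_m$ and their spatial gradients converge, locally uniformly in $\{s>0\}$, to functions $F_j(s,y,t)$ and their gradients. The function $F=(F_1,F_2,F_3)$ takes values in $\mathbb E=T_1^\perp\times T_2^\perp\times T_3^\perp$. By Fatou's lemma, $F$ has $L^2$ norm at most $C$ on
\[
P_1^+=\{s>0,\ s^2+|y|^2<1,\ -1<t\le0\}.
\]
Let
\[
\mathbb L=\{(N_1\xi,N_2\xi,N_3\xi):\xi\in\R^{n-k+1}\}\subset\mathbb E,\qquad\text{so that}\qquad\mathbb L^\perp=\Big\{g\in\mathbb E:\sum_jg_j=0\Big\}.
\]
We write $g=g'+g''$ with $g'\in\mathbb L$ and $g''\in\mathbb L^\perp$.

\begin{prop}\label{heat}
The even extension of $F'$ and the odd extension of $F''$ across $\{s=0\}$ are smooth solutions of the heat equation in $\{s^2+|y|^2<1,\ -1<t\le0\}$. Moreover $F(0,0,0)=0$.
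\end{prop}

\begin{proof}
{\bf The equation in $\{s>0\}$.} Let $\phi\ge0$ be a smooth function of $(s,y,t)$ with compact support in the interior of $P_1^+$, and let $v\in T_j^\perp$ be a unit vector. Choose $A$ with $|f_j^m|\le Ae_m/2$ on $\spt\phi$. In (A4) we use
\[
\Psi=(v\cdot X+Ae_m)\,\phi(T_jX,t),
\]
multiplied by a cut-off function of $N_jX$ which is supported in $\{|N_jX|<Ae_m\}$ and equals 1 near the graph. On the graph $|(\nabla\phi)^\perp|\le Ce_m\phi^{1/2}$, so
\[
(\nabla\Psi-\Psi h)\cdot(h+u^\perp)\le\phi\,v\cdot h+Ce_m^3+C(|u|+|u|^2).
\]
By \eqref{fv},
\[
\int\phi\,v\cdot h\,dV^m_t=-\int v\cdot S\nabla\phi\,dV^m_t=-\int\nabla\phi\cdot\nabla(v\cdot f_j^m)\,ds\,dy+O(e_m^2).
\]
Dividing (A4) by $e_m$ and letting $m\to\infty$, we find
\[
0\le\int(v\cdot F_j)\,\partial_t\phi-\nabla\phi\cdot\nabla(v\cdot F_j)\ ds\,dy\,dt .
\]
Replacing $v$ by $-v$ gives equality. So $F$ solves the heat equation in $\{s>0\}$.

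\smallskip
{\bf Boundary values.} Fix $|y_0|\le1$ and $t_0\in(-1,0]$, and take junction points $(\xi_m,y_0,t_0)$. By Proposition \ref{locate}, $\xi_m/e_m\to\xi$ along a subsequence. Passing to the limit in \eqref{polez} gives, for small $r$,
\begin{equation}\label{bdry}
\int_{\{s>0,\ s^2+|y-y_0|^2<4r^2\}}\sum_j|F_j(s,y,t_0-r^2)-N_j\xi|^2\,ds\,dy\le Cr^{k+1}.
\end{equation}
(This holds first for a.e.\ $r$, and then for all small $r$ by the continuity of $F$.) Since $(N_j\xi)_j\in\mathbb L$, summing over $Cr^{1-k}$ points $y_0$ gives
\begin{equation}\label{dir}
\int_{\{0<s<r,\ |y|<1\}}|F''(s,y,t)|^2\,ds\,dy\le Cr^2\qquad\text{for }-1<t\le-r^2 .
\end{equation}

\smallskip
{\bf Reflection.} Let $\gamma_r(s)=\gamma(s/r)$, where $\gamma$ is smooth, vanishes for $s\le1/2$ and equals 1 for $s\ge1$. Let $\phi$ be smooth with compact support in $\{s^2+|y|^2<1,\ -1<t<-\delta\}$, where $0<\delta<1/16$. The equation in $\{s>0\}$ gives
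\begin{equation}\label{refl}
\int_{\{s>0\}}\gamma_rF\,(\partial_t+\Delta)\phi=-\int_{\{s>0\}}F\,(2\gamma_r'\partial_s\phi+\gamma_r''\phi).
\end{equation}
If $\phi$ is odd in $s$, the last bracket is $O(1/r)$ and is supported in $\{s\le r\}$. By \eqref{dir}, the $\mathbb L^\perp$ component of the right side is $O(r^{1/2})$. Hence the odd extension of $F''$ solves the heat equation weakly.

If $\phi$ is even in $s$, the bracket equals $\gamma_r''\bar\phi$ plus a bounded function supported in $\{s\le r\}$, where $\bar\phi=\phi(0,y,t)$. The map $g\mapsto\sum_jg_j$ vanishes on $\mathbb L^\perp$ and is injective on $\mathbb L$. So, after an integration by parts, the assertion about $F'$ reduces to
\begin{equation}\label{neu}
\lim_{r\to0}\int\gamma_r'\,\bar\phi\ v\cdot\sum_j\partial_sF_j\ ds\,dy\,dt=0\qquad\text{for all }v\in\R^{n-k+1}.
\end{equation}
Apply \eqref{fv} to $Y=(1-\gamma_r(|x|))\bar\phi\,v$, with $r<\sqrt\delta/8$. As $v\perp\Pi$, we have $|v\cdot S\nabla\bar\phi|\le C\omega$. By Proposition \ref{tube}(ii) and the Cauchy--Schwarz inequality,
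\[
\Big|\iint\gamma_r'(|x|)\,\bar\phi\ v\cdot S\nabla|x|\Big|\le C\iint_{\{|x|\le r\}\cap\spt\bar\phi}|h|+\omega\le C(\delta,\phi)\,r^{1/2}e_m .
\]
For fixed $r$, on the $j$-th graph we have $|x|=s+O(e_m^2)$ and $S\nabla|x|=w_j+\partial_sf_j^m+O(e_m^2)$. We sum over $j$, use $\sum w_j=0$, divide by $e_m$ and let $m\to\infty$. This shows that the integral in \eqref{neu} is $O(r^{1/2})$.

Both extensions are therefore $L^2$ weak solutions, and so they are smooth up to $t=0$. At $(y_0,t_0)=(0,0)$ we may take $\xi_m=0$ in \eqref{bdry}, which gives $F(0,0,0)=0$.
\end{proof}

\begin{prop}\label{improve}
There are a constant $C_*=C_*(n,k,p,q)$ and rotations $O_m$ with $|O_m-I|\le C_*e_m$ such that, for every $\lambda\in(0,1/8)$,
\[
\limsup_{m\to\infty}\ e_m^{-1}\,\mu^m(O_mJ,P_{4\lambda})\le C_*\lambda .
\]
\end{prop}

\begin{proof}
By the parity in Proposition \ref{heat}, $(g_j)_j=\partial_sF(0)$ lies in $\mathbb L^\perp$, and $\nabla_yF(0)$ takes values in $\mathbb L$. So $\nabla_yF_j(0)\,y=N_jAy$ for a linear map $A:\Pi\to\R^{n-k+1}$. Interior estimates for the heat equation give $|g_j|+|A|\le C$ and
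\begin{equation}\label{taylor}
|F_j-sg_j-N_jAy|\le C(s^2+|y|^2+|t|)\qquad\text{for }s^2+|y|^2\le\tfrac14,\ |t|\le\tfrac14 .
\end{equation}
Since $\sum g_j=0$, the formula $Bw_j=g_j$ defines a linear map on the plane spanned by the $w_j$. The quadratic form $v\cdot Bv$ on this plane vanishes on three distinct lines, and hence identically. So $B$ extends to a skew-symmetric map of $\R^{n-k+1}$. The skew-symmetric map $\mathsf K=B+A-A^*$ of $\R^n$ satisfies $N_j\mathsf K(sw_j+y)=sg_j+N_jAy$. Put $O_m=\exp(e_m\mathsf K)$.

Fix $\sigma>0$. On the part of the $j$-th graph where $|x|\ge\sigma$, for large $m$,
\[
d_{O_mJ}=|N_jO_m^{-1}X|=|f_j^m-e_m(sg_j+N_jAy)|+O(e_m^2).
\]
Where $|x|<\sigma$ we use $d_{O_mJ}\le d_J+Ce_m$ and Proposition \ref{tube}(i). Together with \eqref{taylor}, this gives
\[
\limsup_{m\to\infty}e_m^{-2}\iint_{P_{4\lambda}}d_{O_mJ}^2\le C\lambda^{k+6}+C\sigma .
\]
Now let $\sigma\to0$.
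\end{proof}

\section{Pointwise estimates: Proof of Theorem \ref{main}}

\begin{prop}\label{decay}
There are $\lambda\in(0,1/8)$, $\varepsilon_1>0$ and $C_2\ge1$ with the following property. Suppose that a flow is admissible in $P_4$ relative to $J$, that $\Theta(0,0)\ge3/2$ and that $e(J,P_4)\le\varepsilon_1$. Write $\mu=\mu(J,P_4)$ and $\|u\|=\|u\|(P_4)$. Then there is a rotation $O$ with
\[
|O-I|\le C_2\mu,\qquad\mu(OJ,P_{4\lambda})\le\lambda^\zeta\max\{\mu,C_2\|u\|\} .
\]
\end{prop}

\begin{proof}
Choose $\lambda$ with $C_*\lambda<\lambda^\zeta$. Suppose that for each $m$ the claim fails with $\varepsilon_1=1/m$ and $C_2=m$. Taking $O=I$ shows that $\mu_m>0$ and $m\|u^m\|\le C(\lambda)\mu_m$. So $e_m/\mu_m\to1$, and Sec.\,7 applies. The rotations of Proposition \ref{improve} then give a contradiction for large $m$.
\end{proof}

\begin{prop}\label{iterate}
Suppose that a flow is admissible in $P_4$ relative to $J$, and that $e=e(J,P_4)$ is small. For each junction point $z=(\Xi,t_0)\in P_2$ there is a triple junction $J_z=\Xi+O_zJ$ with $|O_z-I|\le Ce$ such that, for $0<r\le1$, the flow is admissible in $P_r(z)$ relative to $J_z$ and
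\[
e(J_z,P_r(z))\le Cr^\zeta e .
\]
\end{prop}

\begin{proof}
By (R) and Proposition \ref{locate}, the flow is admissible in $P_1(z)$ relative to $\Xi+J$, with excess at most $Ce$. We apply Proposition \ref{decay} successively in $P_{\lambda^i}(z)$, $i=0,1,\dots$. At each step (R) provides admissibility at the next scale, and $\|u\|(P_{\lambda^i}(z))\le\lambda^{i\zeta}\|u\|(P_1(z))$. By induction we obtain rotations $O_i$, with $O_0=I$, such that
\[
\mu(\Xi+O_iJ,P_{\lambda^i}(z))\le C\lambda^{i\zeta}e,\qquad|O_{i+1}-O_i|\le C\lambda^{i\zeta}e ,
\]
where $C$ is independent of $i$. Let $O_z=\lim O_i$. Then $|O_z-O_i|\le C\lambda^{i\zeta}e$, which gives the estimate. Admissibility at the intermediate radii follows from (R).
\end{proof}

\noindent
{\it Proof of Theorem \ref{main} in case} (a). By Lemma \ref{entropy} the flow is admissible in $P_4$. We use only this fact and the smallness of $e$.

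\smallskip
{\bf The junction set.} The spine of $J_z$ is the graph $x=\ell_z(y)$ of an affine map with $|\nabla\ell_z|\le Ce$. Let $z=(\xi,y,t)$ and $z'=(\xi',y',t')$ be junction points in $P_2$ with $t'\le t$, and put $\delta=|(\xi,y)-(\xi',y')|+|t-t'|^{1/2}$. Then
\begin{equation}\label{ell}
|\xi'-\ell_z(y')|\le Ce\,\delta^{1+\zeta}.
\end{equation}
If $\delta\le1/4$, this is Proposition \ref{locate} applied in $P_{4\delta}(z)$ relative to $J_z$. Otherwise it follows from $|\xi|+|\xi'|\le Ce$.

In particular $|\xi-\xi'|\le Ce\delta$, so $\delta$ is comparable to $|y-y'|+|t-t'|^{1/2}$. Hence for $|y|\le7/4$ and $-4<t\le0$ the junction point given by Proposition \ref{graph}(ii) is unique. We denote it by $(a(y,t),y,t)$.

By \eqref{ell}, $\nabla a(y,t)=\nabla\ell_z$, and $a$ is $\frac{1+\zeta}2$-H\"older continuous in time with constant $Ce$. If $|y'|\le3/2$ and $\delta\le1/4$, then both $\ell_z$ and $\ell_{z'}$ approximate $a(\cdot,t')$ to within $Ce\delta^{1+\zeta}$ on the ball of radius $\delta$ about $y'$. So $|\nabla\ell_z-\nabla\ell_{z'}|\le Ce\delta^\zeta$. This proves the estimate for $a$ in \eqref{est}.

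\smallskip
{\bf The sheets.} Let $z=(a(y_0,t_0),y_0,t_0)$ with $(y_0,t_0)\in Q$. Let $L_{z,j}:T_j\to T_j^\perp$ be the affine function whose graph contains the $j$-th half-plane of $J_z$. For $0<r\le1/4$, apply Proposition \ref{graph}(i) in $P_{4r}(z)$ relative to $J_z$, with $\sigma=1/100$. It represents $\M\cap P_{3r}(z)$, outside the $r/100$-neighborhood of the spine of $J_z$, as three graphs over the half-planes of $J_z$. Since $|O_z-I|\le Ce$, they are also graphs of functions $f_j$ over $T_j$. On
\[
R_{z,r}=\{r/2\le s-a(y_0,t_0)\cdot w_j\le2r,\ |y-y_0|\le r,\ t_0-r^2\le t\le t_0\}
\]
these functions satisfy
\begin{equation}\label{whit}
r^{-1}\sup|f_j-L_{z,j}|+\sup|\nabla f_j-\nabla L_{z,j}|+r^\zeta[f_j]_{1+\zeta}\le Cr^\zeta e .
\end{equation}
Every point $(x,y_0)\in M_{t_0}$ with $0<|x-a(y_0,t_0)|\le1/4$ lies on one of these graphs, for $r=|x-a(y_0,t_0)|$. The points farther from the junction set are covered by Proposition \ref{graph}(i) in $P_4$.

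In each of these representations, $f_j(s,y,t)$ is the unique $v\in T_j^\perp$ such that $sw_j+y+v\in M_t$ and $|v-N_ja|\le(s-a\cdot w_j)/2$, where $a=a(y,t)$. So the local pieces define a single function $f_j$ on $D_j$. By \eqref{whit} it has boundary values $f_j=N_ja$ and $\nabla f_j=\nabla L_{z,j}$. In particular the three graphs are tangent to $J_z$ at $z$, so they meet at 120 degree angles. The assertions about $\spt\|V_t\|$ and $V_t$ follow from Proposition \ref{graph}(i).

It remains to bound $[f_j]_{1+\zeta}$, and it suffices to consider nearby points close to the junction set. If two junction points $z,z'$ are at a small distance $\delta$, then $R_{z,4\delta}$ and $R_{z',4\delta}$ intersect. So \eqref{whit} gives
\begin{equation}\label{slopes}
|\nabla L_{z,j}-\nabla L_{z',j}|\le Ce\delta^\zeta .
\end{equation}
Now take two points of $D_j$ at parabolic distance $\delta$. Let $z,z'$ be the junction points with the same $(y,t)$ coordinates, where $z$ is not earlier than $z'$. Let $r,r'$ be the values of $s-a\cdot w_j$ at the two points.

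If $\delta\le r/2$, both points lie in $R_{z,r}$ and \eqref{whit} applies. Otherwise $r+r'\le C\delta$. Then by \eqref{whit} and \eqref{slopes} the values of $\nabla f_j$ at the two points differ by at most $Ce\delta^\zeta$. If the points have the same $(s,y)$, then
\[
L_{z,j}(s,y)=N_ja+(s-a\cdot w_j)\,\partial_sL_{z,j},
\]
and likewise for $z'$. So \eqref{whit}, \eqref{slopes} and the estimate for $a$ show that the values of $f_j$ differ by at most $Ce\delta^{1+\zeta}$. This proves \eqref{est}. \qed

\medskip\noindent
{\it Proof of Theorem \ref{main} in case} (b). We show that (b) implies (a) when $\varepsilon$ is small. Suppose that a sequence of flows with $e\to0$ satisfies (b) but not (a). Let $t_m<0$ be the last time at which $M^m_t$ meets all three closed balls of radius $1/4$ about the points $2w_j$. As in the proof of Lemma \ref{entropy} we have $\theta\equiv1$, so $t_m\to0$. The flow is admissible in $P_4(0,t_m)$. By case (a) it is therefore regular up to time $t_m$, with the norms in \eqref{est} tending to zero.

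Let $r_m=|t_m|^{1/2}$, and dilate parabolically by $1/r_m$ about $(0,0)$. By (F2), a subsequence converges to a Brakke flow with density at least $3/2$ at $(0,0)$. By \eqref{est}, for $t<-1$ the limit is static and is either empty, a plane or a translate of $J$, with multiplicity 1. Its Gaussian integrals centered at $(0,0)$ are thus at most $3/2$ for $t<-1$. By monotonicity they equal $3/2$ for all $t<0$. Hence the limit is self-similar, and it equals $|J|$ for all $t<0$. In particular $a^m(0,t_m)=o(r_m)$.

Put $z_m=(0,t_m/2)$. For large $m$, the convergence just proved shows that the flow is admissible in $P_{r_m}(z_m)$ relative to $J$. Moreover
\[
\sup_{r_m\le R\le4}e(J,P_R(z_m))\to0 .
\]
Indeed, when $R/r_m$ stays bounded this follows from the same convergence, and when $R$ stays bounded below it follows from \eqref{hyp}. In the remaining range, the times after $t_m$ contribute $O(r_m^2/R^2)$ to $\mu^2$, and the earlier times contribute $o(1)$ by \eqref{est}.

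By Proposition \ref{graph}(i), admissibility in $P_R(z_m)$ now implies admissibility in $P_{R'}(z_m)$ for $R\le R'\le\min\{5R/4,4\}$. So the flow is admissible in $P_4(z_m)$. Then, again by Proposition \ref{graph}(i), $M^m_{t_m/2}$ meets the three closed balls. This contradicts the choice of $t_m$. \qed

\section{Partial regularity: Proof of Theorem \ref{partial}}

Let $\Sigma$ be the set of points having no neighborhood of one of the three stated kinds. It is a closed subset of $\M$. Let $z\in\M$ lie outside the exceptional set of (F4). By assumption, $z$ has a static tangent flow consisting of two or three half-planes, counted with multiplicity. By stationarity it is a plane or a triple junction, with multiplicity 1.

In the first case $\Theta<2$ near $z$, so the flow has multiplicity 1 there, and (F3) applies to suitable rescalings. In the second case Theorem \ref{main}(a) applies to suitable rescalings. Since the tangent flow is static, in both cases we may take the final time to be later than the time of $z$. So $z\notin\Sigma$. Thus $\Sigma$ is contained in the exceptional set of (F4). \qed

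\section{Smoothness up to the junction: Proof of Theorem \ref{smooth}}

By (F3) the flow is smooth away from the junction set. Put $l=k+3$ and $\alpha=1/l$. Since $u=0$, we are free to choose $p,q$ so that $\zeta>1-1/l$. After a rigid motion and a dilation about a given junction point, Theorem \ref{main} applies with this $\zeta$ and with $e$ as small as we wish. Applying (F3) on the regions $R_{z,r}$, relative to the half-planes of $J_z$, gives
\begin{equation}\label{second}
|\nabla^2f_j|+|\partial_tf_j|\le C(s-a\cdot w_j)^{\zeta-1}.
\end{equation}

{\bf Flattening the boundary.} We use a change of variables of the kind introduced in \cite{KNS} and used in \cite{Kru}. Let $\mathcal P:\mathbb E\to\R^{n-k+1}$ be the linear map which vanishes on $\mathbb L^\perp$ and sends $(N_j\xi)_j$ to $\xi$. For small $\sigma\ge0$ consider the equations
\[
s_j=\sigma+w_j\cdot\mathcal Pg,\qquad g=\big(f_i(s_i,y,t)\big)_{i=1}^3,\qquad j=1,2,3 .
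\]
Extend each $f_i$ to $\{s<a\cdot w_i\}$ as a constant in $s$. The contraction principle gives a unique solution $s_j(\sigma,y,t)$. It satisfies $s_j(0,y,t)=a\cdot w_j$ and $s_j-a\cdot w_j=(1+O(e))\sigma$, so the extensions are never used.

By implicit differentiation, $g(\sigma,y,t)$ has $C^{1,\zeta}$ norm $O(e)$ and is smooth for $\sigma>0$. By \eqref{second}, $|\nabla^2g|+|\partial_tg|\le C\sigma^{\zeta-1}$. Since $l(1-\zeta)<1$, the function $g$ belongs to the parabolic Sobolev space $W^{2,1}_l$ up to $\{\sigma=0\}$.

The $j$-th sheet is parametrized by
\[
X_j=\sigma w_j+y+\mathcal K_jg,\qquad\mathcal K_jg=g_j+(w_j\cdot\mathcal Pg)w_j .
\]
Let $S_j$ be its tangent plane and $(G_j^{ab})$ its inverse metric. Both are smooth functions of $\nabla g$. The mean curvature flow equation is $S_j^\perp\mathcal K_j(\partial_tg-G_j^{ab}\partial_{ab}g)=0$. The map $v\mapsto(N_jS_j^\perp\mathcal K_jv)_j$ of $\mathbb E$ is the identity when $\nabla g=0$, so we can solve for $\partial_tg$.

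On $\{\sigma=0\}$ we have $g\in\mathbb L$, and the three unit conormals sum to zero. The $x$-component of the $j$-th inward conormal is $w_j+\partial_\sigma g_j+O(|\nabla g|^2)$, and $v\mapsto\sum_jv_j$ maps $\mathbb L$ isomorphically onto $\R^{n-k+1}$. Altogether,
\begin{equation}\label{system}
\begin{gathered}
\partial_tg=\mathcal A^{ab}(\nabla g)\,\partial_{ab}g\quad\text{in }\{\sigma>0\},\\
g''=0,\qquad\partial_\sigma g'=\mathcal B(\nabla g)\quad\text{on }\{\sigma=0\}.
\end{gathered}
\end{equation}
Here $\mathcal A$ and $\mathcal B$ are smooth, $\mathcal A^{ab}(0)=\delta^{ab}I$, and $\mathcal B$ vanishes at $0$ together with its first derivatives. At $\nabla g=0$ the linearized problem consists of scalar heat equations with Dirichlet or Neumann conditions. The $W^{2,1}_l$ and Schauder theories \cite[Ch.\,IV]{LSU}, \cite{Sol} apply to this problem and to small perturbations of its coefficients.

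\smallskip
{\bf Differences.} Let $\tilde g$ be a translate of $g$, either in $y$ or backwards in time, and let $v=\tilde g-g$. Then
\begin{gather*}
|\partial_tv-\mathcal A^{ab}(\nabla g)\partial_{ab}v|\le C|\nabla^2\tilde g||\nabla v|\quad\text{in }\{\sigma>0\},\\
v''=0,\qquad\partial_\sigma v'=c\cdot\nabla v\quad\text{on }\{\sigma=0\},
\end{gather*}
where $c$ has $\zeta$-H\"older norm $O(e)$. Since $\zeta>1-1/l$, multiplication by $c$ has small norm on the space of traces of gradients of $W^{2,1}_l$ functions. Also, $\nabla^2\tilde g$ is bounded in $L^l$ uniformly in the translation.

Let $Q_r=\{\sigma\ge0,\ \sigma^2+|y|^2<r^2,\ -r^2<t\le0\}$. The local $W^{2,1}_l$ estimate and the embedding $W_l^{2,1}\subset C^{1,\alpha}$ give, for $r<r'\le1/2$ and some exponent $N$,
\[
\|v\|_{C^{1,\alpha}(Q_r)}\le C(r'-r)^{-N}\sup_{Q_{r'}}(|v|+|\nabla v|).
\]
We interpolate $\sup|\nabla v|$ between $\|v\|_{C^{1,\alpha}}$ and $\sup|v|$, and iterate over the radii. This yields
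\[
\|v\|_{C^{1,\alpha}(Q_{1/4})}\le C\sup_{Q_{1/2}}|v| .
\]
For translations in $y$, it follows that $\nabla_yg\in C^{1,\alpha}$. For translations in time, it follows that $\nabla g$ is $\frac{1+\zeta}2$-H\"older continuous in $t$. Hence the restriction of $\mathcal B(\nabla g)$ to $\{\sigma=0\}$ is a $C^{1,\alpha}$ function of $(y,t)$.

We now regard \eqref{system} as a linear problem with H\"older coefficients and with $C^{1,\alpha}$ Neumann data. Schauder theory shows that its $W^{2,1}_l$ solution $g$ is of parabolic class $C^{2,\alpha}$ up to $\{\sigma=0\}$. From this point the usual bootstrap applies, as in \cite[Theorem B]{Kru}, and gives $g\in C^\infty$. Therefore $a=\mathcal Pg(0,\cdot,\cdot)$ and the parametrizations $X_j$ are smooth, and so are the functions $f_j$. \qed

\end{document}
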